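# The Point Spectrum of the Dirac Operator on Infinite Coverings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\widetilde M$ be an infinite normal covering of a closed spin manifold $M$ of dimension at least three. We prove that for a generic metric on $M$, the Dirac operator $D$ on $\widetilde M$ has no nonzero eigenvalue. Except for certain virtually abelian deck groups, its $L^2$-kernel consists of $|\hat A(M)|$ copies of the regular representation. Thus $D$ has point spectrum iff $\hat A(M)\ne0$. We also prove that generically the Laplacian on $\widetilde M$ has no point spectrum.

## 0. Introduction

We ask which $L^2$-eigenvalues of the Dirac operator $D$ are forced by topology. On a symmetric space of noncompact type, Goette and Semmelmann [GS] found that only $0$ can be an eigenvalue, and that it is one iff the compact dual has nonzero $\hat A$-genus. By Hirzebruch proportionality, the compact dual may be replaced by a compact quotient. We show that in this form their answer holds generically on coverings of closed spin manifolds, with no assumption on curvature or symmetry.

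Throughout, $M$ is a closed connected $n$-manifold, and $\widetilde M\to M$ is a connected normal covering with **infinite** deck group $\Gamma$. Metrics, spin structures and potentials are pulled back from $M$, and all operators act on $L^2$-sections over $\widetilde M$. A property is *generic* if it holds on a countable intersection of open dense sets in the $C^\infty$-topology. We call the covering *exceptional* if $n\equiv1,2 \pmod 4$ and $\Gamma$ is virtually abelian with finite centre. Our results are the following.

**Theorem 0.1.** *Let $M$ be spin and $n\ge3$. For a generic metric on $M$, the Dirac operator $D$ on $\widetilde M$ has no nonzero eigenvalue. If the covering is not exceptional, then for a generic metric the following are equivalent:*

1. *$D$ has an eigenvalue;*
2. *$\operatorname{Spec}_p(D)=\{0\}$, all $L^2$-harmonic spinors have the same chirality, and $\ker D\cong\ell^2(\Gamma)^{|\hat A(M)|}$ as a unitary $\Gamma$-module;*
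3. *$\hat A(M)\neq0$.*

**Theorem 0.2.** *Let $n\ge2$. For a generic metric on $M$, and also for a generic metric in any given conformal class, the Laplacian $\Delta$ on $L^2(\widetilde M)$ has no eigenvalue. For every metric, $\Delta+\varphi$ has no eigenvalue for generic real $\varphi\in C^\infty(M)$.*

For instance, the universal covering of a generic closed negatively curved manifold carries no $L^2$-eigenfunction. Neither genericity nor the exclusion of exceptional coverings can be dropped, see Remarks 4.4 and 4.5.

Most earlier work on generic spectra concerns compact manifolds. Uhlenbeck [U] proved that Laplace eigenvalues are generically simple, Zelditch [Z] studied finite coverings, and Dahl [D] treated Dirac eigenvalues in dimension three. After work of Maier [M] and Bär and Dahl [BD], Ammann, Dahl and Humbert [ADH] showed by surgery that the generic Dirac kernel on a closed manifold is as small as the index theorem permits. The statement on $\ker D$ in Theorem 0.1 is the $L^2$-counterpart of their theorem. The implication (3)$\Rightarrow$(1) is due to Atiyah [At] and holds for every metric.

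On infinite coverings, Thomas [T] excluded eigenvalues of periodic Schrödinger operators on Euclidean space, while Kobayashi, Ono and Sunada [KOS] showed that eigenvalues can occur on other manifolds; see the survey [K]. Faust and Kachkovskiy [FK] excluded them for generic potentials on $\mathbb Z^d$-periodic graphs. The proofs in [T] and [FK] use Floquet theory, which is not available for general $\Gamma$. The usual way of removing embedded eigenvalues, as in [CdV] or [AHS], needs information on the continuous spectrum, which we do not have either. We use the $\Gamma$-trace instead.

In Section 1, we observe that at a generic metric every eigenvalue survives all small changes of the metric, with almost its full $\Gamma$-dimension. In Section 2, we show that such an eigenvalue also survives the addition of potentials. In Section 3, a second variation and unique continuation then force its eigenspace to be irreducible, unless it is the Dirac kernel. In Section 4, we conclude from the fact that $\Gamma$ has no discrete series, and we determine the kernel.

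## 1. The Point Spectrum and the $\Gamma$-Dimension

Let $\mathrm{Cl}_n$ be the real Clifford algebra of $\mathbb R^n$, with $v^2=-|v|^2$ and orthonormal generators $c_1,\dots,c_n$. We identify it with $\Lambda^*\mathbb R^n$ as a vector space. Let $*$ be the anti-automorphism with $v^*=-v$, and let $\langle a,b\rangle$ be the scalar part of $ab^*$. Elements of $\Lambda^p$ are symmetric ($a^*=a$) for $p\equiv0,3$ and skew for $p\equiv1,2\pmod 4$.

Let $\mathcal D$ be the Dirac operator of the real spinor bundle with fibre $\mathrm{Cl}_n$ ([LM], II.7). It is odd and commutes with the right action of $\mathrm{Cl}_n$. Its complexification is a sum of copies of $D$ and, for odd $n$, of $-D$.

To treat both theorems together, we let $T$ denote either $\mathcal D$ or an operator $\Delta+\varphi$ on real functions, with $\Delta\geq 0$. In this *scalar case*, $\mathrm{Cl}_n$ is to be replaced by $\mathbb R$. Let $\mathcal N$ be the algebra of bounded operators on real $L^2$-sections that commute with $\Gamma$ and $\mathrm{Cl}_n$. A fundamental domain and a measurable frame give
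$$\mathcal N\cong B(L^2(M))\,\bar\otimes\,\mathrm{Cl}_n\,\bar\otimes\,L_{\mathbb R}(\Gamma),\tag{1.1}$$
where $L_{\mathbb R}(\Gamma)$ is the real form of the group von Neumann algebra $L(\Gamma)$. The $\Gamma$-trace $\tau$ is a faithful normal semifinite trace on $\mathcal N_{\mathbb C}=\mathcal N\otimes\mathbb C$. The spectral projections of $T$ for bounded intervals lie in $\mathcal N$ and have finite trace [At]. We write $\|B\|_2^2=\tau(B^*B)$.

As in [BG], we let the operators of all metrics act on one Hilbert space. Given metrics $g$ and $g'$, there is a unique positive $g$-symmetric endomorphism $A$ of $TM$ that maps $g$-orthonormal frames $(e_i)$ to $g'$-orthonormal frames. It identifies the spinor bundles, and we multiply by the square root of the volume ratio. The usual frame formula for the Dirac operator becomes
$$\mathcal D_{g'}=\sum_i c_i\Bigl(Ae_i+\tfrac12\operatorname{div}_g(Ae_i)\Bigr)+\frac18\sum_{i,j,k\text{ distinct}}g\bigl(A^{-1}[Ae_i,Ae_j],e_k\bigr)\,c_ic_jc_k .\tag{1.2}$$
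In particular, $(\mathcal D_{g'}-i)^{-1}$ is norm continuous in $g'$. The same holds in the scalar case.

**Definition 1.3.** The *mass* of an eigenvalue $\lambda$ of $T$ is the trace $\tau(P)$ of its eigenprojection $P$. Suppose that $T$ belongs to a family of operators parametrized by a topological space. We say that $\lambda$ *persists* in this family if for every $\varepsilon>0$, all members with parameter close to that of $T$ have an eigenvalue in $[\lambda-\varepsilon,\lambda+\varepsilon]$ of mass at least $\tau(P)-\varepsilon$.

**Lemma 1.4.** *Let $T_j\to T$ in the norm resolvent sense and $\lambda_j\to\lambda$. Let $P_j$ and $P$ be the projections onto $\ker(T_j-\lambda_j)$ and $\ker(T-\lambda)$. Then $\limsup\tau(P_j)\le\tau(P)$. If $\tau(P_j)\to\tau(P)$, then $\|P_j-P\|_2\to0$.*

*Proof.* Let $E_r$ be the spectral projection of $T$ for $[\lambda-r,\lambda+r]$. Choose a continuous function $\psi$ supported in this interval, with $\psi=1$ near $\lambda$. Since $\psi(T_j)\to\psi(T)$ in norm, we have $\|(1-E_r)P_j\|\to0$. So $E_r$ is eventually injective on the range of $P_j$, and then $\tau(P_j)\le\tau(E_r)$. It also follows that
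$$\limsup\|(1-P)P_j\|_2^2\le\tau(E_r-P).$$
Now let $r\to0$, and use $\|P_j-P\|_2^2=\tau(P)-\tau(P_j)+2\|(1-P)P_j\|_2^2$. $\square$

**Proposition 1.5.** *In each of the families of Theorems 0.1 and 0.2, all eigenvalues of a generic member persist.*

*Proof.* For a compact interval $I$, let $m_I$ be the largest mass of an eigenvalue in $I$, or $0$ if there is none. By Lemma 1.4, $m_I$ is an upper semicontinuous function on the parameter space, which is completely metrizable. Hence a generic parameter is a point of continuity of $m_I$ for all $I$ with rational endpoints. Apply this to short intervals around a given eigenvalue. $\square$

It remains to find out which eigenvalues can persist.

## 2. Persistent Eigenvalues and Potentials

We want to replace variations of the metric by perturbations of order zero. These will arise as limits of rapidly oscillating metrics. Such metrics are not $C^\infty$-close to the given one, so we first extend persistence by analytic continuation.

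### a) Analytic Continuation of Eigenvalues

The first lemma rests on the subharmonicity of the logarithm of the Fuglede–Kadison determinant, cf. [Br].

**Lemma 2.1.** *Let $C(z)$, $|z|<2$, be a holomorphic column vector with entries in a von Neumann algebra with a faithful normal finite trace $\tau$. If $\dim_\tau\ker C(s)\ge c$ for all $s$ in a nonempty open real interval $J$, then $\dim_\tau\ker C(1)\ge c$.*

*Proof.* If $G$ is a holomorphic column and $S=G^*G$ is invertible, then
$$\partial_z\partial_{\bar z}\,\tau(\log S)=\tau\bigl(S^{-1}G'^*(1-GS^{-1}G^*)G'\bigr)\ge0,$$
because $GS^{-1}G^*$ is a projection.

Let $\Omega$ be an upper half disc about $0$ of radius less than $2$ whose open diameter contains $1$ and meets $J$. Choose $\phi$ continuous on $\overline\Omega$, harmonic and positive in $\Omega$, with boundary values supported in $J$. Write $\phi=\operatorname{Re}h$ with $h$ holomorphic. Taking $G=(1,e^{th}C)$ with $t>0$, we see that
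$$v_t=\tau\log\bigl(1+e^{2t\phi}C^*C\bigr)$$
is subharmonic in $\Omega$.

Put $r=\tau(1)-c$. Since $C$ has rank at most $r$ on $J$, we have $v_t\le c_0+2tr\phi$ on $\partial\Omega$, with $c_0$ independent of $t$. By the maximum principle, this holds in $\Omega$. Divide by $2t\phi$ and let $t\to\infty$. By Fatou's lemma, $C(z)$ has rank at most $r$ for all $z\in\Omega$. The rank is lower semicontinuous, so the same is true at $z=1$. $\square$

By a *disc* we mean a family of closed operators $T(z)$, $|z|<2$, selfadjoint for real $z$, such that $(T(z)-i)^{-1}$ exists and is a holomorphic function with values in $\mathcal N_{\mathbb C}$.

**Lemma 2.2.** *Given $T$, an eigenvalue $\lambda$ and $\varepsilon>0$, there is $\eta>0$ with the following property. Let $T(z)$ be a disc with*
$$\|(T(z)-i)^{-1}-(T-i)^{-1}\|<\eta\quad\text{for all }z.$$
*Suppose that for all $s$ in some nonempty open real interval, $T(s)$ has an eigenvalue within $\eta$ of $\lambda$ of mass at least $c>\varepsilon$. Then $T(1)$ has an eigenvalue within $\varepsilon$ of $\lambda$ of mass at least $c-\varepsilon$.*

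*Proof.* We first open a spectral gap by a perturbation of small rank. Let $P$ be the eigenprojection of $\lambda$. Choose $0<r<\varepsilon$ such that $E=E_{2r}$ satisfies $\tau(E-P)<\varepsilon/2$, and put $K=(\lambda-T)E$. Then $K$ has rank less than $\varepsilon/2$. So adding $K$ to an operator changes the dimension of each eigenspace by less than $\varepsilon/2$. Moreover, $\lambda$ is the only spectral value of $T+K$ in $(\lambda-2r,\lambda+2r)$, and its eigenprojection is $E$.

If $\eta<r$ is small, the resolvents of $T(z)+K$ exist on the circle $|\zeta-\lambda|=r$ and are close to those of $T+K$. The corresponding Riesz projections $E(z)$ are holomorphic and close to $E$. Hence
$$B(z)=\bigl(EE(z)E\bigr)^{-1}E\,(T(z)+K)\,E(z)E$$
is holomorphic with values in the finite algebra $E\mathcal N_{\mathbb C}E$. It is similar to the restriction of $T(z)+K$ to the range of $E(z)$. For real $s$, it is thus similar to a selfadjoint element. Let $m_\mu(s)$ be the masses of its eigenvalues $\mu$.

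In the $k$-th tensor power of $E\mathcal N_{\mathbb C}E$, let $B_j(z)$ be $B(z)$ acting in the $j$-th factor. Consider the column
$$C=(B_1-B_2,\dots,B_{k-1}-B_k).$$
For real $s$, the dimension of its kernel is the measure of the diagonal in $\mathbb R^k$ for the product spectral measure, which is $\sum_\mu m_\mu(s)^k$. On the given interval this is at least $(c-\varepsilon/2)^k$. Lemma 2.1 yields
$$(c-\varepsilon/2)^k\le\sum_\mu m_\mu(1)^k\le\tau(E)\,\max_\mu m_\mu(1)^{k-1}.$$
Letting $k\to\infty$, we get $\max_\mu m_\mu(1)\ge c-\varepsilon/2$. Removing $K$ costs at most another $\varepsilon/2$. $\square$

### b) Oscillating Metrics

Fix a metric $g$, an eigenvalue $\lambda$ of $T$, and a coordinate ball $U\subset M$. In the Dirac case, fix a spin frame over $U$. Put
$$\mathcal A=\begin{cases}\mathrm{Cl}_n&\text{if }T=\mathcal D,\ \lambda\ne0,\\ \mathrm{Cl}_n^{\rm odd}&\text{if }T=\mathcal D,\ \lambda=0,\\ \mathbb R&\text{in the scalar case.}\end{cases}$$
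A *potential* is a function $V\in C_c^\infty(U,\mathcal A)$ with $V^*=V$, acting by left multiplication.

**Theorem 2.3.** *Let $T=\mathcal D_g$ with $n\ge3$, and suppose that $\lambda$ persists in the family of all metrics. Or let $T=\Delta_g$, and suppose that $\lambda$ persists in the conformal class of $g$. Then for every potential $V$, the eigenvalue $\lambda$ persists in the family $T+sV$, $s\in\mathbb R$.*

The second order effect used in Step 3 below is known on the flat 3-torus from [DLV].

*Proof. Step 1: Scalar potentials.* Let $\lambda\ne0$. For $T=\Delta_g$ this is automatic, because $\widetilde M$ is complete and has infinite volume. We claim that $\lambda$ persists in the family $\mathcal D_{g'}+\varphi$, respectively $\Delta_g+\varphi$, where $\varphi$ is a real function and the parameters carry the $C^\infty$-topology.

Let $\varepsilon<|\lambda|$ be small and $I=[\lambda-\varepsilon,\lambda+\varepsilon]$. Each metric $g'$ of the family near $g$ has exactly one eigenvalue $\ell(g')\in I$ of mass at least $\tau(P)-\varepsilon$. Indeed, if uniqueness failed for arbitrarily small $\varepsilon$ and neighbourhoods, Lemma 1.4 would give pairs of mutually orthogonal projections that both converge to $P$. By the same lemma, the graph of $\ell$ is closed. Thus $\ell$ is continuous.

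In the Dirac case, put $f_t=1-\varphi/t$ for $t\in I$. If $(g',\varphi)$ is close to $(g,0)$, the map $t\mapsto\ell(f_t^2g')$ is defined on $I$ and has a fixed point $t$. Since $\mathcal D_{f^2g'}=f^{-1/2}\mathcal D_{g'}f^{-1/2}$, the kernel of
$$\mathcal D_{g'}-tf_t=\mathcal D_{g'}+\varphi-t$$
has dimension at least $\tau(P)-\varepsilon$, as required.

In the scalar case, put $w=f^{(n-2)/2}$. The equation $\Delta_{f^2g}u=tu$ is equivalent to $(\Delta_g-w^{-1}\Delta_gw-tf^2)(wu)=0$. We therefore define $f_t$ as the solution near $1$ of
$$w^{-1}\Delta_gw+tf^2=t-\varphi\quad\text{on }M.$$
For $n=2$ this is explicit. For $n\ge3$, the linearization at $f=1$ is the invertible elliptic operator $\frac{n-2}2\Delta_g+2t$. So $f_t$ exists for small $\varphi$, depends continuously on $t\in I$, and tends to $1$ in $C^\infty$ as $\varphi\to0$. The fixed point argument applies again. This finishes the scalar case.

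*Step 2: A transfer principle.* Suppose that $\lambda$ persists in a family $\mathcal C$ containing $\mathcal D$. Let $\mathcal V$ be a vector space of potentials with the following property.

$(\ast)$ For each $V\in\mathcal V$ with $\|V\|<1/8$, there are discs $T_N(z)$ whose resolvents at $i$ converge uniformly to those of $\mathcal D+z^2V$ as $N\to\infty$. For real $s$, each $T_N(s)$ is a continuous curve in $\mathcal C$ with $T_N(0)=\mathcal D$.

Then $\lambda$ persists in $\mathcal D+\mathcal V$ with respect to the supremum norm. To see this, let $\varepsilon>0$ be small and take $\eta$ from Lemma 2.2. If $\|V\|$ is small and $N$ is large, then $T_N(z)$ is $\eta$-close to $\mathcal D$ in the sense of that lemma. For fixed $N$, persistence in $\mathcal C$ gives the second hypothesis of the lemma on an interval around $0$, with $c=\tau(P)-\varepsilon$. Hence $T_N(1)$ has an eigenvalue within $\varepsilon$ of $\lambda$ of mass at least $\tau(P)-2\varepsilon$. By Lemma 1.4, so does $\mathcal D+V$.

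Below, $T_N(z)\colon H^1\to L^2$ will be differential operators depending holomorphically on $z$. Error terms are uniform in $z$ and, unless stated otherwise, refer to the norm $H^1\to L^2$. To verify $(\ast)$, it suffices to find smooth multiplication operators $G_N(z)$ tending to $1$ in the supremum norm, such that
$$T_N(z)\,G_N(z)=\mathcal D+z^2V+O(N^{-1/2}).\tag{2.4}$$
Indeed, then $(T_N(z)-i)^{-1}=G_N(z)\bigl(\mathcal D+z^2V-i+o(1)\bigr)^{-1}$.

For a finite sum $W=\sum_{\xi\in\mathbb Z^n}W_\xi(x)e^{iN\xi\cdot x}$ with $W_\xi\in C_c^\infty(U,\mathrm{Cl}_n\otimes\mathbb C)$, put
$$[W]=W_0,\qquad \mathcal IW=\sum_{\xi\ne0}(i\xi)^{-1}W_\xi\, e^{iN\xi\cdot x}.$$
Here the covector $\xi$ is regarded as an element of the Clifford algebra by means of $g$. Then
$$\mathcal D\circ N^{-1}\mathcal IW=W-[W]+O(N^{-1}).\tag{2.5}$$

*Step 3: Three-forms.* Every compactly supported 3-form on $U$ is a finite sum
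$$V=\tfrac14\sum_{l\ge1} f_l\,\xi_l\wedge X_l\wedge Y_l ,$$
where $f_l\in C_c^\infty(U)$, $\xi_l=l\,dx^{j_l}$, and $X_l,Y_l$ are orthonormal vector fields annihilated by $\xi_l$. Choose $\chi\in C_c^\infty(U)$ equal to $1$ on the supports of the $f_l$. With $\theta_l=N\xi_l\cdot x$, define symmetric endomorphisms
$$h_l=f_l\,X_l\otimes X_l\,\cos\theta_l+\chi\,(X_l\otimes Y_l+Y_l\otimes X_l)\sin\theta_l,\qquad h=\sum_l h_l .$$
Let $T_N(z)$ be given by (1.2) with $A=1+zN^{-1/2}h$. For real $z$ and large $N$, this is the Dirac operator of a metric.

Write $\dot h_l=\partial h_l/\partial\theta_l$. Since $\xi_l\circ\dot h_l=0$, the first sum in (1.2) differs from its value at $z=0$ by $O(N^{-1/2})$. The second term changes by
$$\frac{zN^{1/2}}4\sum_l\sum_{i,j,k\text{ distinct}}\xi_l(Ae_i)\,g(A^{-1}\dot h_le_j,e_k)\,c_ic_jc_k+O(N^{-1/2}).$$
As $\dot h_l$ is symmetric, we may replace $A^{-1}$ by $A^{-1}-1=-zN^{-1/2}h+O(N^{-1})$. Hence
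$$T_N(z)=\mathcal D+z^2W+O(N^{-1/2}),\qquad W=-\frac14\sum_l\sum_{i,j,k\text{ distinct}}\xi_l(e_i)\,g(h\dot h_le_j,e_k)\,c_ic_jc_k .$$
The frequencies $\pm\xi_l$ are all different. So the nonoscillating part of $h\dot h_l$ maps $X_l$ to $-\frac12f_lY_l$, maps $Y_l$ to $\frac12f_lX_l$, and vanishes on their orthogonal complement. This gives $[W]=V$. By (2.5), equation (2.4) holds with $G_N=1-z^2N^{-1}\mathcal IW$.

If $\lambda\neq0$, Step 1 allows us to add $z^2\varphi$ to $T_N(z)$. Let $\mathcal V_j$ be the space of potentials of degree less than $4j$. Symmetric forms have degree $\equiv0,3\pmod 4$, so Step 2 now shows that $\lambda$ persists in $\mathcal D+\mathcal V_1$.

*Step 4: Higher degrees.* Assume that $\lambda$ persists in $\mathcal D+\mathcal V_j$. Take $\xi_l$ and $\theta_l$ as above, 3-forms $a_l\in\mathcal V_1$, forms $b_l\in\mathcal V_j$ of pure degree, and $V'\in\mathcal V_j$. Put
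$$W=\sum_l(a_l\cos\theta_l+b_l\sin\theta_l),\qquad T_N(z)=\mathcal D+zN^{1/2}W+z^2V',$$
$$G_N(z)=1-zN^{-1/2}\,\mathcal IW+z^2N^{-1}\,\mathcal I(W\,\mathcal IW).$$
Multiplying out and using (2.5), we obtain (2.4) with
$$V=V'-[W\,\mathcal IW]=V'+\sum_l\frac{b_l\xi_la_l-a_l\xi_lb_l}{2|\xi_l|^2}.$$
The $l$-th summand is symmetric and has the parity of $b_l$. It therefore equals $-|\xi_l|^{-2}a_l\wedge\xi_l\wedge b_l$ modulo $\mathcal V_j$. Thus every $V\in\mathcal V_{j+1}$ arises in this way, and $\lambda$ persists in $\mathcal D+\mathcal V_{j+1}$ by Step 2. The theorem follows by induction. $\square$

## 3. The Eigenspace of a Persistent Eigenvalue

We keep $U$ and $\mathcal A$, and let $P\neq0$ be the eigenprojection of $\lambda$. In the Dirac case we assume $n\ge3$. The aim of this section is the following rigidity statement.

**Theorem 3.1.** *Suppose that $\lambda$ persists in the family $T+sV$ for every potential $V$. Let $B\in\mathcal N$ be selfadjoint, and assume that $B$ is odd if $T=\mathcal D$ and $\lambda=0$. Then $PBP\in\mathbb RP$.*

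### a) The First and Second Variation

Let $R$ be the reduced resolvent, equal to $(T-\lambda)^{-1}$ on $\ker P$ and to $0$ on the range of $P$. If $\lambda$ is not isolated in the spectrum, then $R$ is unbounded. It is nevertheless $\tau$-measurable, because the spectral projection of $|R|$ for $(1,\infty)$ has finite trace.

Recall from [N] that the $\tau$-measurable operators form a Hausdorff topological $*$-algebra under convergence in measure. Convergence in $\|\cdot\|$ or in $\|\cdot\|_2$ implies convergence in measure. A null sequence remains one after multiplication by a norm bounded sequence.

**Lemma 3.2.** *Under the hypothesis of Theorem 3.1, for all potentials $V$ and $W$,*
$$PVP\in\mathbb RP\qquad\text{and}\qquad P(VRW+WRV)P\in\mathbb RP .$$

*Proof.* Let $0\ne s_j\to0$. By persistence and Lemma 1.4, the operators $T+s_jV$ have eigenvalues $\lambda+s_j\mu_j$ whose projections satisfy $\|P_j-P\|_2\to0$. We have
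$$(T-\lambda)P_j=s_j(\mu_j-V)P_j .$$
Multiplication by $P$ gives $PVP_j=\mu_jPP_j$. Taking traces, we see that $\mu_j$ converges to some $\mu$. Then $PVP=\mu P$.

Multiplication by $R$ gives $(1-P)P_j=s_jR(\mu_j-V)P_j$. Therefore
$$\frac{\mu_j-\mu}{s_j}\,PP_j=\frac1{s_j}\,PV(1-P)P_j=PVR(\mu_j-V)P_j .$$
The right side converges in measure to $-PVRVP$, while $PP_j\to P\ne0$. So the numbers $(\mu_j-\mu)/s_j$ are bounded, and $PVRVP\in\mathbb RP$. Now polarize. $\square$

### b) The Two-Point Function

We will test Lemma 3.2 on oscillating potentials. The outcome is evaluated with Hobson's formula: if $H$ is a harmonic homogeneous polynomial of degree $k$, then
$$H(\partial_\xi)\,\psi(|\xi|^2)=2^k\,\psi^{(k)}(|\xi|^2)\,H(\xi).\tag{3.3}$$

**Lemma 3.4.** *Let $n\ge3$, and let $\mathcal A$ be $\mathrm{Cl}_n$ or $\mathrm{Cl}_n^{\rm odd}$. Let $\Phi\colon\mathbb R^n\to\mathcal A$ be a homogeneous polynomial of degree $k\ge1$ with $\sum_j c_j\partial_j\Phi=0$ and $\Phi^*=(-1)^k\Phi$. Suppose that*
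$$\bigl\langle\Phi(\partial_\xi),\,a\,\xi\, b\,|\xi|^{-2}\bigr\rangle=0\qquad(\xi\ne0)$$
*for all symmetric $a,b\in\mathcal A$. Then $\Phi=0$.*

*Proof.* The first equation reads $d\Phi+d^*\Phi=0$. In particular, $\Phi$ is harmonic. The form degrees occurring in $\Phi$ are either all $\equiv0,3$ or all $\equiv1,2\pmod4$. So $d\Phi$ and $d^*\Phi$ have no degree in common, and each component $\Phi_p$ is closed and coclosed. It follows that $\Phi_0$ and $\Phi_n$ are constant, hence zero.

Fix $a$ and $b$, and put
$$H_j=\langle\Phi,ac_jb\rangle,\qquad\Psi=\sum_j\xi_jH_j,\qquad H=\sum_j\partial_jH_j .$$
Since $\xi_j|\xi|^{-2}=\partial_j\log|\xi|$, formula (3.3) turns the hypothesis into $\sum_j\partial_j(|\xi|^{-2k}H_j)=0$. This means $|\xi|^2H=2k\Psi$. Applying $\sum\partial_j^2$ gives $(2n+4k-4)H=4kH$. As $n\neq2$, we get $H=0$ and $\Psi=0$. Thus
$$\langle\Phi(\xi),a\xi b\rangle=0\quad\text{for all }\xi\text{ and all symmetric }a,b\in\mathcal A .$$

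Let $0<p<n$ with $\Lambda^p\subset\mathcal A$. Let $c_1,\dots,c_n$ be any orthonormal basis, and take $\xi=c_1$ and $a=c_1c_2c_3$. Then $a\xi b=-c_2c_3b$. Choose a monomial $b$ as follows:

- if $p\equiv0,3\pmod 4$, of degree $p$, containing $c_2$ but not $c_3$;
- if $p\equiv1,2\pmod 4$ and $p\ge2$, of degree $p-2$, containing neither $c_2$ nor $c_3$;
- if $p=1$, equal to $a$.

In each case, $b\in\mathcal A$ is symmetric, and $a\xi b=\pm c_I$ for a fixed index set $I$ of size $p$. So $\langle\Phi_p(c_1),c_I\rangle=0$ for every orthonormal basis.

If $1\in I$, this says that $\iota_\xi\Phi_p(\xi)=0$ for all $\xi$. Cartan's formula for the Euler field then gives
$$(k+p)\Phi_p=d\iota_\xi\Phi_p+\iota_\xi d\Phi_p=0 .$$
If $1\notin I$, it says that $\xi\wedge\Phi_p(\xi)=0$, and the same argument applies to the Hodge dual of $\Phi_p$. $\square$

*Proof of Theorem 3.1.* Let $u$ and $v$ be orthogonal elements of the real Hilbert space $\operatorname{im}P$. By elliptic regularity, for each compact $K\subset\widetilde M$ and each $m$,
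$$\sum_{\gamma\in\Gamma}\|u\|^2_{C^m(\gamma K)}\le C_{K,m}\|u\|^2 .\tag{3.5}$$
Using local frames pulled back from $M$, we may therefore define the smooth function
$$F(x,y)=\operatorname{pr}_{\mathcal A}\sum_{\gamma\in\Gamma}\bigl(u(\gamma x)\,v(\gamma y)^*+v(\gamma x)\,u(\gamma y)^*\bigr),\qquad x,y\in\widetilde M .$$
A change of frames multiplies it on the left and right by elements of $\mathrm{Spin}(n)$. We have $F(y,x)=F(x,y)^*$, and for $a\in\mathcal A$,
$$\langle a,F(x,y)\rangle=\sum_\gamma\Bigl(\langle a\,u(\gamma y),v(\gamma x)\rangle+\langle a\,v(\gamma y),u(\gamma x)\rangle\Bigr).\tag{3.6}$$
For fixed $y$ and a fixed frame at $y$, the function $F(\cdot,y)$ is a section over $\widetilde M$ with $(T-\lambda)F(\cdot,y)=0$. This holds because $T$ commutes with $\Gamma$ and $\mathrm{Cl}_n$, and because the odd part of a harmonic spinor is harmonic. We will show that $F=0$.

*Step 1: $F$ vanishes on the diagonal over $U$.* Identify $U$ with one of its lifts. By Lemma 3.2, $\langle Vu,v\rangle=0$ for every potential $V$. So by (3.6), $F(x,x)$ is orthogonal to all symmetric elements of $\mathcal A$ for $x\in U$. It is itself symmetric, hence zero.

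*Step 2: An asymptotic identity.* Let $a,b\in\mathcal A$ be symmetric and $\xi\in\mathbb R^n\setminus\{0\}$. Let $f,\chi\in C_c^\infty(U)$ be real, with $\chi=1$ near $\operatorname{supp}f$. Put
$$V=fa\,e^{-iN\xi\cdot x},\qquad W=\chi b\,e^{iN\xi\cdot x}.$$
We extend scalar products bilinearly, and write ${}^t$ for the complex linear extension of the adjoint. By bilinearity, Lemma 3.2 gives
$$PVRWP+(PVRWP)^t\in\mathbb CP .$$

Let $Q$ be a properly supported classical parametrix of $T-\lambda$ on $U$, so that $(T-\lambda)Q=1+S$ with $S$ smoothing. Its symbol $q(x,\xi)$ can be taken with values in $\mathcal A\otimes\mathbb C$. The principal symbol is $i\xi|\xi|^{-2}$ in the Dirac case and $|\xi|^{-2}$ in the scalar case. We let $Q$ and $S$ act on each sheet over $U$. Then $RWP=(1-P)QWP-RSWP$, so
$$PVRWP=Y_N-(PVP)\,QWP-PVR\,(SWP),\qquad Y_N=PVQWP .$$
By (3.5) and integration by parts, the norms of $PVP$ and $SWP$ are $O(N^{-\infty})$. Hence
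$$Y_N+Y_N^t\in\mathbb CP+Z_N,$$
where $N^mZ_N\to0$ in measure for every $m$.

By (3.5) and the standard expansion of $e^{-iN\xi\cdot x}Qe^{iN\xi\cdot x}$, the operator $Y_N+Y_N^t$ has an asymptotic expansion in norm in powers of $N^{-1}$. The line $\mathbb CP$ is closed under convergence in measure. So by induction, every coefficient of this expansion lies in $\mathbb CP$. We evaluate the coefficients on the orthogonal pair $u,v$ and use (3.6). This gives
$$\sum_\alpha\frac1{\alpha!}\int_Uf(x)\,\Bigl\langle a\,(\partial_\xi^\alpha q)(x,N\xi)\,b,\ (-i\partial_y)^\alpha F(x,y)\big|_{y=x}\Bigr\rangle\,d\mathrm{vol}(x)=0\tag{3.7}$$
as a formal series in $N^{-1}$.

*Step 3: $F$ vanishes to infinite order on the diagonal over $U$.* Suppose that all derivatives of $F$ of order less than $k$ vanish there. By Step 1, this holds for $k=1$. Then
$$F(x+z,x)=\Phi_x(z)+O(|z|^{k+1})$$
with a homogeneous polynomial $\Phi_x$ of degree $k$ on $T_xM$. We also have $F(x,x+z)=\Phi_x(-z)+O(|z|^{k+1})$, so $\Phi_x^*=(-1)^k\Phi_x$. In orthonormal coordinates on $T_xM$, the equation for $F(\cdot,x)$ gives $\sum c_j\partial_j\Phi_x=0$ in the Dirac case. In the scalar case it shows that $\Phi_x$ is harmonic.

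In (3.7), all terms with $|\alpha|<k$ vanish. The highest remaining power of $N$ comes only from $|\alpha|=k$ and the principal symbol. Since $f$ is arbitrary, we obtain for all $x\in U$
$$\bigl\langle\Phi_x(\partial_\xi),a\xi b\,|\xi|^{-2}\bigr\rangle=0,\qquad\text{respectively}\qquad\Phi_x(\partial_\xi)\,|\xi|^{-2}=0 .$$
By Lemma 3.4, respectively by (3.3), we have $\Phi_x=0$. This completes the induction on $k$.

*Step 4: Conclusion.* Aronszajn's strong unique continuation theorem [Ar] applies to $\mathcal D^2-\lambda^2$ and to $\Delta+\varphi-\lambda$. As $\widetilde M$ is connected, $F(\cdot,y)=0$ for all $y\in U$. By symmetry, $F(\cdot,y)$ then vanishes on $U$ for every $y\in\widetilde M$. A second application gives $F=0$.

By (3.6), this implies
$$\langle Bu,v\rangle+\langle Bv,u\rangle=0$$
whenever, in terms of (1.1), $B$ is the tensor product of a rank one operator, an element of $\mathcal A$ and an element of $\Gamma$. Such operators span a weakly dense subspace of $\mathcal N$, or of its odd part if $\mathcal A=\mathrm{Cl}_n^{\rm odd}$. So for $B$ as in the theorem, $\langle Bu,v\rangle=0$ for all orthogonal $u,v\in\operatorname{im}P$. Every vector in $\operatorname{im}P$ is then an eigenvector of $PBP$, and hence $PBP\in\mathbb RP$. $\square$

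## 4. Generic Point Spectrum and the $\hat A$-Genus

We now determine the persistent eigenvalues. Here the infinite order of $\Gamma$ becomes essential.

**Theorem 4.1.** *Under the hypothesis of Theorem 3.1, we have $T=\mathcal D$ and $\lambda=0$.*

*Proof.* Otherwise, all selfadjoint elements of $P\mathcal NP$ are multiples of $P$. For $x\ne0$ in this algebra, $x^*x$ and $xx^*$ are then invertible, and so is $x$. By the Gelfand–Mazur theorem, $P\mathcal NP$ is finite dimensional. Hence $\mathcal N_{\mathbb C}$ has a minimal projection, and by (1.1) so does $L(\Gamma)$.

In a finite von Neumann algebra, a minimal projection lies in a direct summand that is a matrix algebra. So $\ell^2(\Gamma)$ has a nonzero finite dimensional subrepresentation. This is impossible: the matrix coefficients of $\ell^2(\Gamma)$ tend to zero at infinity, while unitary matrices have determinant of modulus one. $\square$

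For the kernel we need two known facts. First, if a finitely generated group $\Gamma$ is not virtually abelian, then $L(\Gamma)$ is of type $\mathrm{II}_1$ ([L1], Lemma 9.4). Second, Atiyah's $L^2$-index theorem holds for the centre-valued dimension $\dim^u$ of Hilbert $L(\Gamma)$-modules ([L2], [S]). That is, for even $n$,
$$\dim^u\ker D^+-\dim^u\ker D^-=\hat A(M)\cdot1 .$$

**Theorem 4.2.** *Let $n\ge3$, and suppose that $0$ is an eigenvalue of $\mathcal D$ that persists in the family of all metrics. If the covering is not exceptional, then $\hat A(M)\ne0$, one of the spaces $\ker D^\pm$ is zero, and the other is isomorphic to $\ell^2(\Gamma)^{|\hat A(M)|}$.*

*Proof.* The projection $P$ onto $\ker\mathcal D$ is even. By Theorems 2.3 and 3.1, $P\mathcal NP$ has no nonzero odd selfadjoint element. So all its odd elements are skew.

Let $\omega$ be left multiplication by the volume form. It commutes with $P$. If $n\equiv3\pmod4$, then $\omega P$ is odd, selfadjoint and nonzero, which is a contradiction.

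In the other dimensions, let $x\in P\mathcal NP$ be odd. For even $a\in P\mathcal NP$, both $x$ and $ax$ are skew, so
$$ax=xa^* .$$
We claim that $x=0$. As the covering is not exceptional and $\Gamma$ is finitely generated, one of the following cases applies.

- If $n\equiv0\pmod 4$, then $a=\omega P$ is selfadjoint, invertible in $P\mathcal NP$, and anticommutes with $x$. So $x=0$.
- If $\Gamma$ has a central element $\gamma$ of infinite order, then $a=(\gamma-\gamma^{-1})P$ is central, skew, and injective on $\operatorname{im}P$. Again $x=0$.
- Let $\Gamma$ be not virtually abelian. For even $a,b\in P\mathcal NP$ we have $abx=xb^*a^*=bax$. Hence the range projection $e$ of $x$, which is even, makes $e\mathcal N^{\rm ev}e$ commutative. But $\mathcal N^{\rm ev}_{\mathbb C}$ is of type II by (1.1), so $e=0$.

Thus $P\mathcal NP$ has no nonzero odd element. In particular $n$ is even, since otherwise $\omega P$ would be one.

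Now $\mathcal N_{\mathbb C}$ is the algebra of $\Gamma$-invariant operators on complex $L^2$-spinors, graded by chirality. Here $P=P^++P^-$, where $P^\pm$ projects onto $\ker D^\pm$. We have shown that $P^-\mathcal N_{\mathbb C}P^+=0$. So $P^+$ and $P^-$ have orthogonal central supports $z^+$ and $z^-$.

Orient $M$ so that $\hat A(M)\ge0$. Multiplying the index formula by $z^-$ gives $-\dim^u\ker D^-=\hat A(M)z^-$. Hence $\ker D^-=0$ and $\dim^u\ker D^+=\hat A(M)\cdot1$. A Hilbert module of finite $\Gamma$-dimension is determined by its centre-valued dimension, so $\ker D^+\cong\ell^2(\Gamma)^{\hat A(M)}$. Since $P\neq0$, we have $\hat A(M)\ne0$. $\square$

*Proof of Theorems 0.1 and 0.2.* By Proposition 1.5, all eigenvalues of a generic operator persist in the family under consideration. They then satisfy the hypothesis of Theorem 3.1. This is immediate for the family $\Delta+\varphi$, and follows from Theorem 2.3 for the families of metrics. So Theorem 4.1 gives Theorem 0.2 and the first assertion of Theorem 0.1.

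Theorem 4.2 shows that (1) implies (2) and (3). Clearly (2) implies (1), and (3) implies (1) by the $L^2$-index theorem. $\square$

In the Dirac case, we changed the metric only inside $U$. Hence Theorem 0.1 also holds within the space of metrics that agree with a given one outside an arbitrary nonempty open set.

The theorem also determines the growth of harmonic spinors on finite coverings.

**Corollary 4.3.** *Let $M$ be as in Theorem 0.1, and assume that the covering is not exceptional. Let $\Gamma_1\supset\Gamma_2\supset\cdots$ be normal subgroups of finite index in $\Gamma$ with trivial intersection, and let $D_j$ be the Dirac operator of $\widetilde M/\Gamma_j$. For a generic metric on $M$,*
$$\lim_{j\to\infty}\frac{\dim\ker D_j}{[\Gamma:\Gamma_j]}=|\hat A(M)| .$$

*Proof.* The index theorem gives the lower bound for each $j$. Let $\psi\ge0$ be a Schwartz function with $\psi(0)=1$ and compactly supported Fourier transform. By finite propagation speed, for fixed $r$ and large $j$,
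$$\dim\ker D_j\le\operatorname{tr}\psi(rD_j)=[\Gamma:\Gamma_j]\,\operatorname{tr}_\Gamma\psi(rD).$$
As $r\to\infty$, the last trace tends to $\dim_\Gamma\ker D=|\hat A(M)|$. $\square$

**Remark 4.4.** Special metrics can have more point spectrum. Let $M_0$ be the connected sum of a K3 surface and $S^1\times S^3$, and give $M=M_0\times S^2$ a product metric. Then $\hat A(M)=0$. But the universal covering of $M_0$ has $L^2$-harmonic spinors, and their products with eigenspinors of $S^2$ produce nonzero eigenvalues of $D^2$, hence of $D$.

For the Laplacian, take $\widetilde M=\mathrm{SL}(2,\mathbb R)$ with a left invariant, right $\mathrm{SO}(2)$-invariant metric, and let $\Gamma$ be a cocompact lattice. Matrix coefficients of the discrete series then give $L^2$-eigenfunctions.

**Remark 4.5.** On exceptional coverings, an index mod 2 can force a kernel. Let $B$ be a closed simply connected spin 8-manifold with $\hat A(B)=1$, and put $M=(S^1\times B)\,\#\,(S^1\times S^8)$. Map the two generators of $\pi_1(M)$ to those of $\Gamma=\mathbb Z/2*\mathbb Z/2$.

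The regular representation of $\Gamma$ is a direct integral of copies of the complexified representations $E_\theta$, in which the generators act on $\mathbb R^2$ by reflections in two lines at angle $\theta$. The mod 2 index of the Dirac operator of $M$ twisted by $E_\theta$ does not depend on $\theta$. For $\theta=0$, it is the sum of the $\alpha$-invariants of the two spin structures on $S^1\times B$, which is $1$. Hence $\ker D\ne0$ on $\widetilde M$ for every metric, although $n=9$.
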